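\documentclass[11pt,leqno,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Frac}{Frac}
\newcommand{\bA}{{\mathbf A}}
\newcommand{\bG}{{\mathbf G}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\cE}{{\mathcal E}}
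\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\mm}{{\mathbf m}}
\newcommand{\nn}{{\mathbf n}}

\begin{document}

\title[Vanishing order of $L_p(\pi,\chi,s)$ at $s=0$]{Eisenstein series and vanishing order of $p$-adic standard $L$-series at $s=0$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\chi$ be a Hecke character of finite order of a totally real field, locally trivial at $r$ places above $p$. Spie{\ss} proved that $L_p(\chi,s)$ vanishes to order at least $r$ at $s=0$. We prove the same bound for the twist by $\chi$ of the $p$-adic standard $L$-series of any ordinary Hilbert--Siegel cusp form of genus $g$. His theorem is the case $g=0$. We also express the $r$-th derivative as a $p$-adic mean of Gross regulators. For the adjoint $L$-series of a Hilbert modular form with trivial character which comes from a definite quaternion algebra, we show that this mean is the $\cL$-invariant.
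\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a totally real field of degree $d>1$, let $p$ be any prime and let $S_p$ be the set of places above $p$. For a Hecke character $\chi$ of finite order put
\[
R=\{\fp\in S_p\mid \chi_\fp=1\},\qquad r=\sharp R .
\]
If $\chi$ is totally odd it has a $p$-adic $L$-series $L_p(\chi,s)$ \cite{CN,DR}. Every place in $R$ contributes an Euler factor vanishing at $s=0$, and Gross \cite{Gross} predicted a zero of order $r$. Spie{\ss} \cite{Sp} used Shintani cocycles to prove
\begin{equation}\label{spiess}
\ord_{s=0}L_p(\chi,s)\ge r .
\end{equation}

For characters much more is now known. There is an integral refinement of \eqref{spiess} \cite{DS}, a version for Artin characters \cite{Bu}, and a formula for the $r$-th derivative in terms of Gross's regulator \cite{DKV}. Equality in \eqref{spiess} follows from the $p$-adic Schanuel conjecture, a proof of which has just been announced \cite{OAI}. We do not use that announcement.

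The factor $1-\chi(\fp)\Nm(\fp)^{-s}$ responsible for \eqref{spiess} also occurs in standard $L$-series of every odd degree $2g+1$. Greenberg's conjecture \cite{Gr} predicts a zero of the same order for them. Our aim is to extend \eqref{spiess} from degree $1$ to degree $2g+1$.

Fix a field isomorphism $\bC\cong\bC_p$. Let $\pi$ be a cuspidal automorphic representation of $\Sp_{2g}(\bA_F)$. We assume that for each real place $\tau$ the component $\pi_\tau$ is the holomorphic discrete series of some weight $\lambda_{\tau,1}\ge\dots\ge\lambda_{\tau,g}\ge g+1$. We call $\pi$ {\it ordinary} if $\pi_p=\bigotimes_{\fp\mid p}\pi_\fp$ embeds in the normalized induction, from the Siegel parabolic, of an irreducible representation $\sigma=\bigotimes\sigma_\fp$ of $\GL_g(F\otimes\bQ_p)$ whose central character satisfies
\begin{equation}\label{ordinary}
v_p(\omega_\sigma(p))=-\sum_{\tau,i}(\lambda_{\tau,i}-i).
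\end{equation}
This is the usual condition that the normalized $U_p$-operator has a unit eigenvalue. Let $L_{S_p}(\pi\times\chi,s)$ be the standard $L$-series, with its Euler factors at all finite places outside $S_p$. The modification at $p$ prescribed by Coates and Perrin-Riou is
\[
L^*(\pi,\chi,s)=L_{S_p}(\pi\times\chi,s)\prod_{\fp\mid p}\gamma(s,\sigma_\fp\otimes\chi_\fp)^{-1}.
\]
Let $\Gamma$ be the Galois group of the cyclotomic $\bZ_p$-extension of $F$ and $\Lambda$ the ring of bounded $\bC_p$-valued measures on $\Gamma$. Write $\cN$ for the cyclotomic character and $\langle\,\cdot\,\rangle^s=\exp_p(s\log_p\cN)$.

\begin{theorem}\label{main}
Let $g\ge0$, let $\pi$ be ordinary and assume $\chi_\tau(-1)=(-1)^{g+1}$ for all real $\tau$.

\noindent (a) There is a unique $\zeta_{\pi,\chi}\in\Frac\Lambda$ with $\zeta_{\pi,\chi}(\eta)=L^*(\pi,\chi\eta,0)$ for all characters $\eta$ of $\Gamma$ of finite order.

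\noindent (b) The function $L_p(\pi,\chi,s)=\zeta_{\pi,\chi}(\langle\,\cdot\,\rangle^{-s})$ satisfies
\begin{equation}\label{bound}
\ord_{s=0}L_p(\pi,\chi,s)\ge r .
\end{equation}
\end{theorem}

The sign condition says that $s=0$ is critical. Nothing is assumed about the level of $\pi$, the conductor of $\chi$ or the decomposition of $p$. Since $\bC$ is identified with $\bC_p$ no period appears; dividing by one would only change $L_p$ by a constant. For $g=0$ the group is trivial, $L_p(\pi,\chi,s)=L_p(\chi,s)$, and \eqref{bound} is \eqref{spiess}.

To decide whether \eqref{bound} is an equality one needs the $r$-th derivative. It should be an $\cL$-invariant times
\[
L^\flat(\pi,\chi)=\lim_{s\to0}\ L^*(\pi,\chi,s)\prod_{\fp\in R}(1-\Nm(\fp)^{-s})^{-1}.
\]
We prove this for adjoint $L$-series. Let $\Pi$ be a cuspidal representation of $\PGL_2(\bA_F)$ which is in the discrete series at all real places. Its adjoint $L$-series is the standard $L$-series of a holomorphic constituent $\pi$ of $\Pi|_{\SL_2}$. We call $\Pi$ ordinary if $\pi$ is, and write $\Ad\Pi$ for the pair $(\pi,1)$. Here $r=\sharp S_p$. Let $\cL(\Pi)$ be the $r\times r$ Jacobian of the $U_\fp$-eigenvalues in the Hida family through $\Pi$ (Def.\ \ref{Linv}).

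\begin{theorem}\label{adjoint}
Let $\Pi$ be ordinary. Assume that $d$ is even or that $\Pi_v$ is square-integrable for some finite $v\nmid p$. Then $L^\flat(\Ad\Pi)\ne0$ and
\[
\frac1{r!}\,L_p^{(r)}(\Ad\Pi,0)=\cL(\Pi)\,L^\flat(\Ad\Pi).
\]
In particular \eqref{bound} is an equality if and only if $\cL(\Pi)\ne0$.
\end{theorem}

Under suitable hypotheses Hida \cite{H09} has identified this Jacobian with Greenberg's invariant, up to normalization. For an elliptic curve with split multiplicative reduction above $p$ it is a product of logarithms of norms of Tate periods, divided by their orders. If $p$ splits completely these logarithms are non-zero by \cite{BDGP}.

For $F=\bQ$, $p$-adic standard $L$-series were constructed by B\"ocherer--Schmidt \cite{BS} and Liu \cite{Liu}. There $r\le1$, and \eqref{bound} is read off from the interpolation formula. First derivatives over $\bQ$ were computed by Dasgupta \cite{Da} for $g=1$ and by Liu--Rosso \cite{LiR} in a semistable case. Rosso \cite{Ro} treated Hilbert modular forms with $p$ inert and $\Pi_p$ Steinberg. We know of no earlier proof of \eqref{bound} for arbitrary $r$, even when $g=1$.

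The construction of $\zeta_{\pi,\chi}$ uses the doubling method, and our sections at $p$ and at infinity are adapted from \cite{Liu}. The Fourier coefficients of the Eisenstein series are Hecke $L$-values of characters $\chi\chi_T$, and as in \cite{BS,Liu} the quadratic characters $\chi_T$ which occur are trivial above $p$. We deduce that $L_p(\pi,\chi,s)$ is a limit of bounded linear combinations of the series $L_p(\chi\chi_T,s)$, to each of which \eqref{spiess} applies. Thus the case $g=0$ is an input and is not reproved. It is essential that the ramified places create no further zeros, and we achieve this by working at $s=1$ and applying the functional equation.

For $g=1$ the pulled back Eisenstein series is related to the trace formula, an idea going back to Zagier \cite{Za}. The new ingredient for Thm.\ \ref{adjoint} is a trace formula in which each elliptic term is weighted by a Gross regulator (Prop.\ \ref{wtf}). For other pairs $(\pi,\chi)$ we obtain only the limit formula of Prop.\ \ref{mean}, and we do not prove that \eqref{bound} is always an equality.

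\medskip
\paragraph{\bf Notation} Put $\bA=\bA_F$, $F_p=F\otimes\bQ_p$, $\cO_p=\cO_F\otimes\bZ_p$ and $F_\infty=F\otimes\bR$. At a finite place $v$ let $\varpi_v$ be a uniformizer and $q_v=\Nm(v)$. Local factors refer to the standard character $\psi$ of $\bA/F$, with $\psi_\tau(x)=e^{2\pi ix}$. A subscript $p$ denotes the product over $S_p$. Characters of $\Gamma$ of finite order are viewed as Hecke characters, $\varpi_v$ corresponding to the arithmetic Frobenius. They satisfy $\eta_\tau=1$ and $\eta_p(-1)=1$. We write $\mu(\eta)=\int\eta\,d\mu$ and let $\bC_p[\Gamma]\subset\Lambda$ be the span of the Dirac measures. The symbol $e_K$ denotes averaging over a compact group $K$. Finally put
\[
|\lambda|=\sum_{\tau,i}\lambda_{\tau,i},\qquad a=\omega_\sigma(p)\,p^{-dg(g+1)/2},
\]
so that \eqref{ordinary} reads $v_p(a)=-|\lambda|$.

\section{Hecke $L$-series and standard $L$-series}\label{sec:recall}

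\paragraph{\bf The case of genus zero} We shall use the following results.

\begin{theorem}\label{known}
Let $\chi$ be totally odd.

\noindent (a) {\rm(\cite{CN,DR})} There is $\zeta_\chi\in\Frac\Lambda$ with $\zeta_\chi(\eta)=L_{S_p}(\chi\eta,0)$ and $\zeta_\chi(\langle\,\cdot\,\rangle^{-s})=L_p(\chi,s)$. For every $c$ in the absolute Galois group of $F$, the element $(1-\chi(c)\cN(c)[c])\zeta_\chi$ is a measure of norm $\le1$.

\noindent (b) {\rm(\cite{Sp})} The inequality \eqref{spiess} holds.

\noindent (c) {\rm(\cite{DKV})} $L_p^{(r)}(\chi,0)/r!=\cR(\chi)L_{S_p-R}(\chi,0)$, where $\cR(\chi)$ is Gross's regulator.
\end{theorem}

We need the definition of $\cR(\chi)$ only when $\chi$ belongs to a quadratic CM extension split at all of $S_p$. Embed this extension in $F_p$ over $F$, and let $z_1,\dots,z_r$ be independent $p$-units of relative norm $1$. With $\ell_\fp=\log_p\circ\Nm_{F_\fp/\bQ_p}$ and $\log_pp=0$ one has
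\begin{equation}\label{reg}
\cR(\chi)=\det(-\ell_\fp(z_i))/\det(\ord_\fp(z_i)).
\end{equation}

\paragraph{\bf The doubling integral} From now on $g\ge1$. Put $G=\Sp_{2g}$ and $H=\Sp_{4g}$. In both groups we write
\[
\mm(A)=\begin{pmatrix}A&0\\0&{}^tA^{-1}\end{pmatrix},\qquad \nn(X)=\begin{pmatrix}1&X\\0&1\end{pmatrix},\qquad w=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.
\]
Let $\iota:G\times G\to H$ be the embedding which forms the diagonal sum in each of the four blocks. Let $y^\dagger$ be the conjugate of $y\in G$ by $\diag(1_g,-1_g)$. Fix $\delta\in H(F)$ with lower half $\left(\begin{smallmatrix}1&1&0&0\\0&0&1&-1\end{smallmatrix}\right)$.

Throughout we put $\theta=(\chi\eta)^{-1}$. Let $I(u,\theta)$ be the induced representation consisting of the functions on $H(\bA)$ with
\[
f(\nn(X)\mm(A)h)=\theta(\det A)|\det A|^{u+g}f(h),
\]
and let $E(f)$ be the Siegel Eisenstein series of a section $f=\bigotimes f_v$. For pure tensors $\varphi\in\pi$ and $\varphi'\in\pi^\vee$, and an automorphic form $\Phi$ on $G\times G$, put
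\[
\cZ(\Phi)=\iint_{(G(F)\backslash G(\bA))^2}\Phi(x,y^\dagger)\varphi'(x)\varphi(y)\,dx\,dy .
\]
The basic identity of \cite{GPSR} is the following equality of meromorphic functions of $u$, the integrals being convergent for $\operatorname{Re}u\gg0$:
\begin{equation}\label{basic}
\cZ(E(f)\circ\iota)=\prod_vZ_v(f_v),\qquad Z_v(f_v)=\int_{G(F_v)}f_v(\delta\iota(1,y^\dagger))\langle\pi_v(y)\varphi_v,\varphi'_v\rangle\,dy .
\end{equation}

For $T\in\Sym_{2g}(F)$ put
\[
W_T(f_v)(h)=\int_{\Sym_{2g}(F_v)}f_v(w\nn(X)h)\psi(-\tr TX)\,dX .
\]
If $\det T\neq0$ let $\chi_T$ be the character of $F(\sqrt{(-1)^g\det T})/F$. We need two local facts at a finite place $v$.

\smallskip
\noindent (L1) Suppose that $v\nmid2$ and that $\pi_v,\theta_v,\psi_v$ are unramified. Take normalized spherical vectors and the spherical section with
\[
f_v(1)=L(u+g,\theta_v)\prod_{j=0}^{g-1}L(2u+2j,\theta_v^2).
\]
Then $Z_v(f_v)=L(u,\pi_v\times\theta_v)$ \cite{GPSR}. For $\det T\ne0$ the quotient $W_T(f_v)(1)/L(u,\theta_v\chi_{T,v})$ is a polynomial in $\theta(\varpi_v)q_v^{-u-g}$ with integer coefficients. It vanishes unless $T$ is integral at $v$, and equals $1$ if $T$ is unimodular at $v$ (\cite{Sh97}, Thm.\ 13.6).

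\smallskip
\noindent (L2) Call a section {\it polynomial} if it is a $\bC[q_v^{\pm u}]$-linear combination of standard sections. For these, $Z_v(f_v)/L(u,\pi_v\times\theta_v)$ lies in $\bC[q_v^{\pm u}]$. For a suitable polynomial section and suitable $\varphi_v,\varphi'_v$ this quotient is non-zero at $u=1$. This is (\cite{Ya}, Thm.\ 5.2), since the good sections considered there are holomorphic at $u=1$.

\medskip
\paragraph{\bf The functional equation} By \cite{LaR} we have
\[
\gamma_p(u,\pi\times\theta)=\gamma_p(u,\theta)\,\gamma_p(u,\sigma\otimes\theta)\,\gamma_p(u,\sigma^\vee\otimes\theta).
\]
The $L$-factor at $\tau$ is $\Gamma_\bR(u+1)\prod_i\Gamma_\bC(u+\lambda_{\tau,i}-i)$, which is finite at $u=0$ and $u=1$. Hence the global functional equation can be written as
\begin{equation}\label{fe}
\gamma_p(u,\theta)^{-1}\gamma_p(u,\sigma\otimes\theta)^{-1}L_{S_p}(\pi\times\theta,u)=\epsilon(u)\,\eta(\mathfrak n)^{-1}L^*(\pi,\chi\eta,1-u).
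\end{equation}
Here $\mathfrak n$ is an ideal prime to $p$, the function $\epsilon$ is holomorphic and non-zero at $u=1$, and neither depends on $\eta$.

\section{Local sections}\label{sec:local}

\paragraph{\bf Finite places prime to $p$} Let $S_0$ be a finite set of finite places, disjoint from $S_p$, such that (L1) applies outside $S_0\cup S_p$. At those outside places we use the data of (L1). For $v\in S_0$ choose data as in (L2) for the character $\chi_v^{-1}$, with non-zero quotient at $u=1$. Substituting $\eta(\varpi_v)^{-1}q_v^{-u}$ for $q_v^{-u}$ gives a section for $\theta_v$. It is fixed by an open subgroup which does not depend on $\eta$.

\medskip
\paragraph{\bf Real places} Let $j(h,i)$ be the usual automorphy factor on $H(\bR)$ and put $f^\circ_u(h)=j(h,i)^{-g-1}|j(h,i)|^{1-u}$. By \cite{Sh82}, for $\det T\ne0$ the function $W_T(f_u^\circ)$ is entire in $u$. It vanishes at $u=1$ unless $T$ is positive definite, and in that case
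\begin{equation}\label{warch}
W_T(f_1^\circ)(h)=C\det(T)^{1/2}j(h,i)^{-g-1}e^{2\pi i\tr(T\,h(i))}
\end{equation}
with $C$ independent of $T$. Put $n_\tau=\sum_i(\lambda_{\tau,i}-g-1)$.

\begin{lemma}\label{arch}
There is an element $\Delta$ of degree $\le n_\tau$ in the enveloping algebra of $H(\bR)$ such that $f_\tau=\Delta f^\circ_u$ has the following properties at $u=1$. It is a holomorphic vector of weight $\lambda_\tau$ for each factor of $G(\bR)\times G(\bR)$, and $Z_\tau(f_\tau)$ is finite and non-zero for suitable $\varphi_\tau,\varphi_\tau'$.
\end{lemma}

\begin{proof}
Let $V=\bR^{2g+2}$ be Euclidean space. Let $\omega$ denote the Weil representations of $G(\bR)$ and $H(\bR)$ on the Schwartz spaces of $V^g$ and $V^{2g}$. A Schwartz function $\phi$ on $V^{2g}$ gives the section $f_\phi(h)=(\omega(h)\phi)(0)$ at $u=1$, and the Gaussian gives $f_1^\circ$.

By \cite{KV} there is a pluriharmonic polynomial of degree $n_\tau$ on $V^g$ whose product $\phi_1$ with the Gaussian is a holomorphic vector generating $\pi_\tau$. The same is true of $\overline{\phi}_1$. Put $\phi=\phi_1\otimes\overline\phi_1$. The section $f_\phi$ depends only on the $O(V)$-average of $\phi$. This average is the Gaussian times a polynomial of degree $\le n_\tau$ in the entries of the Gram matrix. The Lie algebra of $\{\nn(X)\}$ acts through multiplication by these entries, so $f_\phi=\Delta f_1^\circ$ with $\deg\Delta\le n_\tau$.

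The functional $\phi\mapsto f_\phi(\delta)$ is a non-zero multiple of integration over the diagonal of $V^g\times V^g$. Also $\omega(y^\dagger)\overline\phi_1=\overline{\omega(y)\phi_1}$. Since $\pi_\tau$ is tempered, $Z_\tau$ converges near $u=1$ (\cite{Ya}, Lemma 7.2). If $\varphi_\tau$ corresponds to $\phi_1$ and $\varphi_\tau'$ to its conjugate, the value at $u=1$ is therefore a non-zero multiple of $\int|(\omega(y)\phi_1,\phi_1)|^2dy>0$.
\end{proof}

\paragraph{\bf Places above $p$} By Frobenius reciprocity there is a surjection $\pr:\pi_p\to\sigma$ with
\[
\pr\circ\,\pi_p(\nn(X)\mm(Y))=|\det Y|^{(g+1)/2}\sigma(Y)\circ\pr .
\]
Let $\cX=\Sym_g(p^{-e}\cO_p)$, with $e$ so large that the dual lattice $\cX^\perp$ lies in $\Sym_g(p\cO_p)$. Put $N_0=\nn(\cX)$.

Choose an $N_0$-fixed vector $\varphi_p$ with $v_0=\pr(\pi_p(w)\varphi_p)\neq0$. To find one, start from any vector with the second property and apply $\mm(p^{-j})$ with $j\gg0$. Choose $v_0'\in\sigma^\vee$ with $\langle v_0,v_0'\rangle=1$, and an open subgroup $K'\subseteq\GL_g(\cO_p)$ which is stable under transposition and fixes $v_0'$. For a small congruence subgroup $\overline N_0$ of the opposite unipotent radical, $K_0=N_0\,\mm(K')\,\overline N_0$ is a compact open subgroup of $G(F_p)$. Put $\varphi_p'=v_0'\circ\pr\circ\, e_{K_0}$.

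We write symmetric matrices of size $2g$ as
\[
T=\begin{pmatrix}T_1&B/2\\{}^tB/2&T_2\end{pmatrix},\qquad X=\begin{pmatrix}X_1&Y\\{}^tY&X_2\end{pmatrix}.
\]
For $m\ge0$ define
\begin{equation}\label{wp}
\begin{gathered}
\beta_m(B)=\theta_p(\det B)\,|\det B|^{u-g-1}\,1_{K'}(p^{2m}B),\\
\widehat\Psi_m(T)=1_{\cX^\perp}(T_1)\,1_{\cX^\perp}(T_2)\,\beta_m(B),
\end{gathered}
\end{equation}
and let $\Psi_m(X)=\int\widehat\Psi_m(T)\psi(\tr TX)\,dT$. If $h\in H(F_p)$ has lower half $(C\ C')$ with $C$ invertible, put
\[
f_{p,m}(h)=\theta_p(\det C)^{-1}|\det C|^{-u-g}\Psi_m(C^{-1}C').
\]
Otherwise put $f_{p,m}(h)=0$. Then $W_T(f_{p,m})(1)=\widehat\Psi_m(T)$.

\begin{lemma}\label{atp}
(a) If $\widehat\Psi_m(T)\ne0$ then $(-1)^g\det(2T)\in\det(B)^2(1+4p\cO_p)$. In particular $\det T\ne0$ and $\chi_{T,\fp}=1$ for all $\fp\mid p$.

\noindent (b) There is $m(\eta)$ such that for $m\ge m(\eta)$ the section $f_{p,m}$ is fixed by $\iota(K_0\times K_0)$ and
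\[
Z_p(f_{p,m})=C_p\,a^{2m}\,\gamma_p(u,\sigma\otimes\theta)^{-1},
\]
where $C_p\neq0$ is independent of $m$, $u$ and $\eta$.
\end{lemma}

\begin{proof}
(a) We have $(-1)^g\det(2T)=\det(B)^2\det(1-4B^{-1}T_1\,{}^tB^{-1}T_2)$, and $1+4p\cO_p$ consists of squares.

(b) Right translation by $\mm(A)$ replaces $\widehat\Psi(T)$ by $\theta_p(\det A)^{-1}|\det A|^{g+1-u}\widehat\Psi({}^tATA)$. Hence $f_{p,0}$ is fixed by $\iota(\mm(K')\times\mm(K'))$, and $f_{p,m}$ is the average of $\mm(p^m)f_{p,0}$ over $\iota(N_0\times N_0)$. For large $m$ the section $\mm(p^m)f_{p,0}$ is also fixed by $\iota(\overline N_0\times\overline N_0)$. The average is then an average over $\iota(K_0\times K_0)$, which proves the invariance.

The function $y\mapsto f_{p,m}(\delta\iota(1,y^\dagger))$ is supported on the elements $y=\nn(X_1)\mm(Y)w\nn(X_2)$. There it equals
\[
\theta_p(\det Y)|\det Y|^{u+g}\,\Psi_m\begin{pmatrix}-X_1&Y\\{}^tY&-X_2\end{pmatrix}.
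\]
The last factor is a constant multiple of $1_\cX(X_1)1_\cX(X_2)\widehat\beta_m(Y)$, where $\widehat\beta_m(Y)=\int\beta_m(B)\psi(\tr{}^tBY)\,dB$. The support of $\widehat\beta_m$ shrinks to $0$ as $m\to\infty$. So for large $m$ and $Y$ in this support, $\pi_p(\mm(Y)w)\varphi_p$ is fixed by $\overline N_0$. This gives
\[
\langle\pi_p(y)\varphi_p,\varphi_p'\rangle=|\det Y|^{(g+1)/2}\langle\sigma(Y)v_0,v_0'\rangle .
\]
As $dy=|\det Y|^{-g-1}dX_1\,d^*Y\,dX_2$, the integral $Z_p(f_{p,m})$ is a constant multiple of
\[
\int_{\GL_g(F_p)}\widehat\beta_m(Y)\,\theta_p(\det Y)\,|\det Y|^{u+\frac{g-1}2}\langle\sigma(Y)v_0,v_0'\rangle\,d^*Y .
\]
By the local functional equation of Godement--Jacquet \cite{GJ} this equals, up to a sign independent of $\eta$,
\[
\gamma_p(u,\sigma\otimes\theta)^{-1}\int_{p^{-2m}K'}|\det B|^{-\frac{g+1}2}\langle\sigma({}^tB^{-1})v_0,v_0'\rangle\,d^*B .
\]
The last integral is $\operatorname{vol}(K')\,a^{2m}$.
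\end{proof}

\section{Integrality properties of Fourier coefficients}

Let $f_m$ be the product of the local sections just chosen, with $f_{p,m}$ at $p$. Put
\[
\cE_m(\eta)=\gamma_p(u,\theta)^{-1}E(f_m),\qquad \cE_m^\flat=\cE_m(1)\prod_{\fp\in R}(1-\Nm(\fp)^{u-1})^{-1}.
\]

\begin{prop}\label{fourier}
(a) These series are holomorphic at $u=1$. Denote their values there by the same symbols. For $m\ge m(\eta)$, resp.\ $m\ge m(1)$, their pullbacks by $\iota$ lie in a finite dimensional space $\cM$ which is independent of $m$ and $\eta$.

\noindent (b) Fix $T_1,T_2\in\Sym_g(F)$ and $h\in\iota(G(F_\infty)^2)$. For each $m$ there is a finite set of totally positive matrices $T$ with diagonal blocks $T_1,T_2$ and $\chi_{T,p}=1$, and there are elements $c_m(T)\in\bC_p[\Gamma]$, such that the $T$-th Fourier coefficients at $h$ are
\begin{align*}
\cE_m(\eta)_T(h)&=c_m(T)(\eta)\,L_{S_p}(\chi\chi_T\eta,0),\\
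\cE^\flat_{m,T}(h)&=c_m(T)(1)\,L_{S_p-R}(\chi\chi_T,0).
\end{align*}
All other coefficients with these diagonal blocks vanish. The measures $a^{-2m}c_m(T)$ are bounded independently of $m$ and $T$.

\noindent (c) The number $a^{-2m}\cZ(\cE_m(\eta)\circ\iota)$ is independent of $m\ge m(\eta)$. There is $P\in\bC_p[\Gamma]$ with $P(1)\ne0$ such that this number equals $P(\eta)L^*(\pi,\chi\eta,0)$ whenever $P(\eta)\ne0$. Moreover $a^{-2m}\cZ(\cE^\flat_m\circ\iota)=P(1)L^\flat(\pi,\chi)$ for $m\ge m(1)$.
\end{prop}

\begin{proof}
(a) The section at $p$ is supported on the big cell. So on $H(F_\infty)$ every Fourier coefficient of $E(f_m)$ is the product of the $W_T(f_v)$. By Lemma \ref{atp} (a), only invertible $T$ with $\chi_{T,p}=1$ occur. For finite $v\nmid p$ put $W_{T,v}^*=W_T(f_v)(1)/L(u,\theta_v\chi_{T,v})$. The $T$-th coefficient of $\cE_m(\eta)$ is
\begin{equation}\label{coeff}
\gamma_p(u,\theta)^{-1}L_{S_p}(\theta\chi_T,u)\cdot\widehat\Psi_m(T)\cdot\prod_{v\nmid p\infty}W^*_{T,v}\cdot\prod_\tau W_T(f_\tau)(h_\tau).
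\end{equation}

Each $W^*_{T,v}$ is a Laurent polynomial in $\eta(\varpi_v)^{-1}q_v^{-u}$. For $v\notin S_0$ its coefficients are $p$-integral by (L1). For $v\in S_0$ the integral $W_T(f_v)(1)$ can be taken over a compact open subgroup \cite{Ka}. It is thus a finite sum of values of $f_v$, multiplied by roots of unity and by volumes which are $p$-adic units. By the Iwasawa decomposition the coefficients of these values are $p$-adically bounded. Hence the coefficients of $W^*_{T,v}$ are bounded independently of $T$. Also $W^*_{T,v}=0$ for $T$ outside a lattice.

The factor $\gamma_p(u,\theta)^{-1}$ is holomorphic at $u=1$. For $\eta=1$ it remains so after division by $\prod_{\fp\in R}(1-\Nm(\fp)^{u-1})$. If $T$ is positive definite at $\tau$ then $\theta\chi_T$ is odd at $\tau$. So the Hecke $L$-series in \eqref{coeff} can have a pole only if $T$ is positive definite at no real place. In that case the pole is simple, while the last product has a zero of order at least $d\ge2$. Thus all coefficients of both series are holomorphic at $u=1$, and vanish there unless $T$ is totally positive.

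By strong approximation an automorphic form is determined by its restriction to $H(F_\infty)$. Hence neither series has a pole at $u=1$. By Lemmas \ref{arch} and \ref{atp} (b) the pullbacks are holomorphic modular forms of a fixed weight and level, spherical outside $S_0\cup S_p$. We take for $\cM$ the space of all such forms.

(b) Only finitely many totally positive $T$ with given diagonal blocks lie in a given lattice. For these we apply the functional equation of $L(\theta\chi_T,u)$. Since $\chi_{T,p}=1$, its factor at $p$ is exactly $\gamma_p(u,\theta)$. So the first factor of \eqref{coeff} is
\[
\prod_\tau\gamma(u,\sign)\prod_{v\nmid p\infty}\varepsilon(u,\theta_v\chi_{T,v})\cdot L_{S_p}(\chi\chi_T\eta,1-u).
\]
At $u=1$ the first product is a non-zero constant. The second is a $p$-adic unit, independent of $\eta$, times a value of $\eta$. This gives both formulas.

It remains to estimate the factors at $p$ and at infinity. Recall that $B\in p^{-2m}K'$.
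\begin{itemize}
\item By \eqref{wp}, $\widehat\Psi_m(T)$ is a root of unity times a value of $\eta$ times $p^{-2mg^2d}$.
\item By Lemma \ref{atp} (a), $\prod_\tau\det(\tau T)^{1/2}$ has valuation $-2mgd+O(1)$.
\item Applying $\Delta$ multiplies \eqref{warch} by a polynomial of degree $\le n_\tau$ in the entries of $\tau T$, with coefficients depending only on $h$. Its value has valuation $\ge-2mn_\tau+O(1)$.
\item The exponential in \eqref{warch} depends only on $T_1$, $T_2$ and $h$.
\end{itemize}
Since $g^2d+gd+\sum_\tau n_\tau=|\lambda|=-v_p(a)$, the bound follows.

(c) Insert (L1), (L2) and Lemmas \ref{arch} and \ref{atp} (b) into \eqref{basic}, and apply \eqref{fe}. The element $P$ is the product of a non-zero constant, a Dirac measure, and the Laurent polynomials of (L2) for $v\in S_0$.
\end{proof}

\section{A trace formula weighted by Gross regulators}\label{sec:trace}

This section is needed only for Thm.\ \ref{adjoint}. Number the places above $p$ as $\fp_1,\dots,\fp_r$, and abbreviate $\ell_{\fp_i},\varpi_{\fp_i}$ to $\ell_i,\varpi_i$.

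\medskip
\paragraph{\bf Definition of $\cL(\Pi)$} Let $D$ be a totally definite quaternion algebra over $F$ which is split above $p$. Put $\bG=D^*/F^*$, so that $\bG(F_p)=\PGL_2(F_p)$, and write $t(z)=\diag(z,1)$. Given even weights $k_\tau\ge2$ put
\[
W=\bigotimes_\tau\Sym^{k_\tau-2}\otimes{\det}^{1-k_\tau/2},\qquad \kappa_0(z)=\prod_\tau\tau(z)^{1-k_\tau/2}\quad(z\in F_p^*).
\]
Let $\cO$ be the ring of integers of a large finite extension of $\bQ_p$. Put
\[
A=\cO[x_1,\dots,x_r]/(x_1,\dots,x_r)^2,\qquad \kappa=\kappa_0\cdot\Big(1+\sum_jx_j\ell_j\Big),
\]
and let $\partial_j$ be the map which takes the coefficient of $x_j$.

Fix an open subgroup $J\subseteq\cO_p^*$. Fix also a compact open $K^p\subset\bG(\bA^{p,\infty})$ so small that $\bG(F)$ acts freely on $\bG(\bA^\infty)/K^p\PGL_2(\cO_p)$. For large $N$ consider the monoid of classes of matrices $y=(y_{ij})\in M_2(\cO_p)\cap\GL_2(F_p)$ with $p^N\mid y_{21}$ and $y_{22}\in\cO_p^*$. On it, $\{y\}=\det(y)/y_{22}^2$ is multiplicative modulo $1+p^N\cO_p$. The elements with $\{y\}\in J$ form a group $I$, and those with $\{y\}\in zJ$ form the double coset $It(z)I$.

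Given $n$, take $N$ so large that $\kappa\equiv1\bmod p^n$ on $1+p^N\cO_p$. Let $M_n$ be the free $A/p^n$-module of functions $\phi:\bG(F)\backslash\bG(\bA^\infty)/K^p\to A/p^n$ with $\phi(by)=\kappa(\{y\})^{-1}\phi(b)$ for $y\in I$. The Hecke algebra of $K^p$ acts on it, and commutes with the operators
\[
(U_z\phi)(b)=\sum_{y\in It(z)I/I}\kappa_0(z)^{-1}\kappa(\{y\})\,\phi(by)\qquad(z\in\cO_p\cap F_p^*).
\]
These satisfy $U_{zz'}=U_zU_{z'}$.

We use Hida's control theorem \cite{H89} in the following form. The part of $M_n$ on which $U_p$ is invertible does not depend on $N$. It is the reduction modulo $p^n$ of a finite free $A$-module $M$. Finally $(M/(x_j))[1/p]$ is the ordinary part of the space of classical forms of weight $W$ and level $K^pI$.

This classical space is a direct sum of pairwise non-isomorphic, absolutely irreducible modules $(\Pi^{p,\infty})^{K^p}$, one for each ordinary $\Pi$ of this weight and level. (We identify $\Pi$ with its Jacquet--Langlands transfer.) By strong multiplicity one there is a corresponding decomposition $M[1/p]=\bigoplus M(\Pi)$. By Nakayama's lemma the Hecke algebra spans the endomorphism ring of $M(\Pi)$ over $A[1/p]$. Hence $U_{\varpi_i}$ acts on $M(\Pi)$ by a scalar $\alpha_i$.

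\begin{definition}\label{Linv}
$\cL(\Pi)=\det\big(-\partial_j\alpha_i/\alpha_i(0)\big)_{1\le i,j\le r}$.
\end{definition}

This is unchanged by shrinking the level. It is also unchanged by quadratic twists of $\Pi$, which multiply each $\alpha_i$ by a sign.

\medskip
\paragraph{\bf The formula} For $z\in p\cO_p\cap F_p^*$ put
\[
\cP(z)=\bG(F)\backslash\{(\xi,b)\in\bG(F)\times\bG(\bA^\infty)\mid b_p^{-1}\xi b_p\in t(zJ)\}/K^pt(J).
\]
Here $\bG(F)$ acts by conjugation on $\xi$ and by left translation on $b$. For such a pair, $F(\xi)$ is a CM extension split above $p$; let $\chi_\xi$ be its character. For $f$ in the Hecke algebra of $K^p$ and a function $\rho$ on quadratic characters put
\[
\Sigma_\rho(f,z)=\kappa_0(z)^{-1}\sum_{(\xi,b)\in\cP(z)}f((b^{-1}\xi b)^p)\,\tr W(\xi)\,\rho(\chi_\xi).
\]
Let $t_\Pi(f,z)$ be the trace of $fU_z$ on $M(\Pi)/(x_j)$.

\begin{prop}\label{wtf}
As $z\to0$ in $F_p$ we have
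\[
\Sigma_1(f,z)-\sum_\Pi t_\Pi(f,z)\to0,\qquad \Sigma_\cR(f,z)-\sum_\Pi\cL(\Pi)\,t_\Pi(f,z)\to0 .
\]
\end{prop}

\begin{proof}
We may assume that $f$ is the characteristic function of a double coset. Fix $n$. For commuting matrices $V_0,\dots,V_r$ over $A$, $A[1/p]$ or $A/p^n$ put
\[
\Theta=\sum_{\nu,\nu'\in\mathfrak S_r}\sign(\nu\nu')\tr\big(\partial_{\nu'(1)}V_{\nu(1)}\cdots\partial_{\nu'(r)}V_{\nu(r)}\cdot V_0(0)\big).
\]
The chain $\sum_\nu\sign(\nu)\,V_0\otimes V_{\nu(1)}\otimes\dots\otimes V_{\nu(r)}$ is a Hochschild cycle. The number $\Theta$ is obtained from its class by applying the trace map, passing to differential forms, and evaluating on $\partial_1\wedge\dots\wedge\partial_r$. Inner automorphisms act trivially on Hochschild homology (\cite{Lo}, Ch.\ 1). So $\Theta$ is independent of the basis, and it is clearly additive in direct sums.

We compute $\Theta$ on $M_n$ in two ways, for $V_i=U_{\varpi_i}$ and $V_0=fU_{z/\varpi_1\cdots\varpi_r}$.

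{\it The spectral side.} For small $z$ the operator $V_0$ kills the non-ordinary part of $M_n$. So $\Theta$ is the reduction of the same invariant for $M$, which can be computed on $\bigoplus M(\Pi)$. There the $V_i$ with $i\ge1$ are scalars. Hence
\begin{equation}\label{spectral}
\Theta\equiv(-1)^rr!\sum_\Pi\cL(\Pi)\,t_\Pi(f,z)\mod p^n .
\end{equation}

{\it The geometric side.} Choose representatives $b_1,b_2,\dots$ of $\bG(F)\backslash\bG(\bA^\infty)/K^pI$, which gives a basis of $M_n$. The $(k,l)$ entry of $U_z$ is the sum of $\kappa_0(z)^{-1}\kappa(\{b_k^{-1}\xi b_l\})$ over the $\xi\in\bG(F)$ with $b_k^{-1}\xi b_l\in K^pIt(z)I$. We think of these $\xi$ as edges from $k$ to $l$. Applying $\partial_j$ weights an edge by $\ell_j(\{b_k^{-1}\xi b_l\})$.

Multiplication gives a bijection $It(z)I\times_IIt(z')I\to It(zz')I$, so edges factor uniquely. Each trace in $\Theta$ is therefore a sum over the pairs $(\xi,b_k)$ with $b_k^{-1}\xi b_k\in\operatorname{supp}(f)\times It(z)I$. Each pair carries the weights of the first $r$ edges of its factorization.

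By Hensel's lemma an element $y\in It(z)I$ has a small eigenvalue with eigenvector in ${}^t(1,p^N\cO_p)$, and a unit eigenvalue $\equiv y_{22}\bmod p^N$ with eigenvector in ${}^t(\cO_p,1)$. So $y$ is conjugate to some $t(z')$, with $z'\in\{y\}(1+p^N\cO_p)$, by an element of $I$ which is unique up to $t(J)$. This identifies our pairs with the finite set $\cP\subseteq\cP(z)$ on which $f\ne0$. Write $b_p^{-1}\xi b_p=t(z_\xi)$. The trace of $fU_z$ on $M_n/(x_j)$ is then $\sum_\cP\kappa_0(z_\xi/z)$. Since $\tr W(\xi)/\kappa_0(z_\xi)\to1$ uniformly as $z\to0$, the first assertion follows.

Let $e\in\bZ^r$ act on $\cP$ by $(\xi,b)\mapsto(\xi,b\,t(\varpi^e))$, where $\varpi^e=\prod\varpi_i^{e_i}$. An orbit $\bZ^r/L$ is the set of vertices of a cubical decomposition of the torus $\bR^r/L$. By uniqueness of factorization, the first $r$ edges attached to $(\xi,b)$ and $\nu$ form the monotone path of type $\nu$ in the unit cube based at $(\xi,b)$.

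Write $b=\xi'b_k\,y(b)$ with $\xi'\in\bG(F)$ and $y(b)\in K^pI$. The weight of the edge from $b$ to $b\,t(\varpi_i)$ is
\[
\ell_j(\varpi_i)+\ell_j(\{y(b)\})-\ell_j(\{y(b\,t(\varpi_i))\}) .
\]
These weights define a $1$-cocycle $c_j$ on the torus with values in $\bZ/p^n$. The alternating sum over monotone paths is the cubical formula for the cup product. Hence the orbit contributes to $\Theta$ the amount
\[
r!\,\kappa_0(z_\xi/z)\,(c_1\cup\dots\cup c_r)[\bR^r/L]=r!\,\kappa_0(z_\xi/z)\det\big(c_j(e^{(i)})\big),
\]
where $e^{(1)},\dots,e^{(r)}$ is an oriented basis of $L$.

If $e\in L$ then $b\,t(\varpi^e)=\xi_e\,b\,y$, with $\xi_e\in F(\xi)^*/F^*$ and $y\in K^pt(J)$. Put $z_e=\xi_e/\overline{\xi_e}$. It is a $p$-unit of relative norm $1$, because $\xi_e$ lies in a compact subgroup away from $p$. For the embedding $F(\xi)\to F_p$ determined by $b_p$ we have $t(z_e)=t(\varpi^e)y_p^{-1}$. Thus $\ord_{\fp_j}(z_e)=e_j$ and $c_j(e)=\ell_j(z_e)$. By \eqref{reg},
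\[
\det\big(\ell_j(z_{e^{(i)}})\big)=(-1)^r\,[\bZ^r:L]\,\cR(\chi_\xi).
\]
In particular $[\bZ^r:L]\,\cR(\chi_\xi)\in\bZ_p$. Summing over the orbits gives
\[
\Theta\equiv(-1)^rr!\sum_\cP\kappa_0(z_\xi/z)\,\cR(\chi_\xi)\equiv(-1)^rr!\,\Sigma_\cR(f,z)\mod p^n
\]
for small $z$. We compare this with \eqref{spectral} and let $n\to\infty$.
\end{proof}

\section{$L_p(\pi,\chi,s)$ via Eisenstein series and proof of the main results}

\paragraph{\bf Proof of Theorem \ref{main}} For $g=0$ this is Thm.\ \ref{known}, so let $g\ge1$. Fourier coefficients at points of $G(F_\infty)^2$ separate the elements of the finite dimensional space $\cM$. So on $\cM$ we can write $\cZ$ as a finite sum
\begin{equation}\label{lin}
\cZ(\Phi)=\sum_iC_i\,\Phi_{T_1^i,T_2^i}(h_i).
\end{equation}
The $(T_1,T_2)$-coefficient of a pullback is the sum of the $T$-coefficients over all $B$.

Choose an element $c$ of the absolute Galois group of $F$ which is a $2\ord(\chi)$-th power and such that $\cN(c)$ has infinite order. Then $\chi\chi_T(c)=1$ for every $T$. Put $Q=1-\cN(c)[c]$, which vanishes at no character of finite order. With the elements $c^i_m(T)$ given by Prop.\ \ref{fourier} (b) for $(T_1^i,T_2^i,\iota(h_i))$, define
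\begin{equation}\label{mum}
\mu_m=\sum_iC_i\sum_Ta^{-2m}c_m^i(T)\cdot Q\,\zeta_{\chi\chi_T}.
\end{equation}
The characters $\chi\chi_T$ are totally odd. By Thm.\ \ref{known} (a) and Prop.\ \ref{fourier} (b), the $\mu_m$ are uniformly bounded measures, and
\[
\mu_m(\eta)=Q(\eta)\,a^{-2m}\cZ(\cE_m(\eta)\circ\iota)\qquad\text{for }m\ge m(\eta).
\]
By Prop.\ \ref{fourier} (c) this is independent of $m$. So the images of the $\mu_m$ on each finite quotient of $\Gamma$ are eventually constant, and they define a bounded measure $\mu$. Uniform boundedness gives
\begin{equation}\label{weak}
\int_\Gamma\phi\,d\mu=\lim_{m\to\infty}\int_\Gamma\phi\,d\mu_m\qquad\text{for every continuous }\phi:\Gamma\to\bC_p.
\end{equation}

Put $\zeta_{\pi,\chi}=\mu/(PQ)$. It has the required value at every $\eta$ with $P(\eta)\ne0$. These include $\eta=1$ and all but finitely many $\eta$, because $P$ is a product of non-zero Laurent polynomials in Frobenius elements of infinite order. The ring $\Lambda$ is a domain, and a measure vanishing at almost all $\eta$ is killed by some $[c']-1\ne0$. So these values already determine $\zeta_{\pi,\chi}$. Applying the construction to $\chi\eta_0$ and using this uniqueness gives the interpolation formula at any $\eta_0$. This proves (a).

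Since $\chi_{T,p}=1$, each $\chi\chi_T$ in \eqref{mum} is trivial at the $r$ places of $R$. By Thm.\ \ref{known} (b), the function $\mu_m(\langle\,\cdot\,\rangle^{-s})$ vanishes to order at least $r$ at $s=0$. This means that $\int(\log_p\cN)^k\,d\mu_m=0$ for $k<r$. By \eqref{weak} the same holds for $\mu$. As $P(1)Q(1)\ne0$, (b) follows. \qed

\medskip
\paragraph{\bf The $r$-th derivative} For $T$ with diagonal blocks $T_1^i,T_2^i$ put
\[
w_m(i,T)=C_i\,P(1)^{-1}a^{-2m}\,\cE^\flat_{m,T}(\iota(h_i)).
\]

\begin{prop}\label{mean}
For large $m$ we have $\sum_{i,T}w_m(i,T)=L^\flat(\pi,\chi)$. Moreover
\[
\frac1{r!}L_p^{(r)}(\pi,\chi,0)=\lim_{m\to\infty}\sum_{i,T}w_m(i,T)\,\cR(\chi\chi_T).
\]
\end{prop}

\begin{proof}
The first formula follows from \eqref{lin} and Prop.\ \ref{fourier} (c). For the second, differentiate \eqref{mum} $r$ times. By Thm.\ \ref{known} (b), only the terms in which all derivatives fall on $\zeta_{\chi\chi_T}$ survive. Now use Thm.\ \ref{known} (c), Prop.\ \ref{fourier} (b) and \eqref{weak}.
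\end{proof}

\paragraph{\bf Proof of Theorem \ref{adjoint}} Here $g=1$, $\chi=1$, and $\lambda_\tau=k_\tau$ is the weight of $\Pi_\tau$. The normalized $U_\fp$-eigenvalues are integral, so ordinarity makes each of them a unit. Thus $v_p(\sigma_\fp(p))<0$ and $\sigma_\fp\ne1$. It follows that $\gamma_p(u,\sigma)^{-1}$ does not vanish at $u=1$. Since $L(\Ad\Pi,1)\ne0$, \eqref{fe} shows that $L^\flat(\Ad\Pi)\neq0$.

By hypothesis $\Pi$ comes from an algebra $D$ as in section \ref{sec:trace}. Let $V$ be $D$ with its norm form. As before, a Schwartz function $\phi$ on $V(\bA)^2$ gives a section $f_\phi(h)=(\omega(h)\phi)(0)$ at $u=1$.

\smallskip
{\it Step 1: choice of sections.} We arrange that for $u=1$ and $\eta=1$ all local sections have the form $f_{\phi_v}$, with $\phi_v$ even in the first variable.

By \cite{Shi} we can choose $\pi$ with non-zero theta lift to $O(V)$. By the Siegel--Weil formula \cite{KR}, the Petersson norm of this lift is a multiple of \eqref{basic} at $u=1$ for a section $f_\phi$. The local and global adjoint $L$-factors are finite at $u=1$. So for each $v\in S_0$ some $Z_v(f_{\phi_v})$ is non-zero, and we use the standard section through $f_{\phi_v}$ in (L2). As $\pi$ has trivial central character, $\phi_v$ can be replaced by its even part.

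At the unramified and real places our sections already have the required form. At $p$ we take $K'$ to contain $-1\in\cO_\fp^*$ for every $\fp$. The Gram map $V(F_p)^2\to\Sym_2(F_p)$ is a surjective submersion over the invertible matrices. Up to a constant, $W_T(f_{\phi_p})(1)$ is the density of the image of $\phi_p$ under this map. We can therefore choose $\phi_p$, depending on $m$, for which it equals $\widehat\Psi_m$. Then $f_{\phi_p}$ and $f_{p,m}$ agree on the big cell, hence everywhere.

\smallskip
{\it Step 2: Fourier coefficients as elliptic terms.} Fix one of the triples $(T_1,T_2,h)$ in \eqref{lin}. We may assume that $T_1,T_2$ are totally positive and lie in $\cX^\perp$, since otherwise the coefficients vanish. Put $J=\{y^2\mid y\in K'\}$ and $z_m=T_1T_2\,p^{4m}$. We claim that there is a function $f$ on $\bG(\bA^{p,\infty})$, independent of $m$, such that for large $m$ and all $\rho$
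\begin{equation}\label{link}
\sum_B\rho(\chi_T)\,\cE^\flat_{m,T}(\iota(h))=p^{-4md}\,\kappa_0(z_m)\,\Sigma_\rho(f,z_m).
\end{equation}
Below, ``constant'' means independent of $m$ and $B$.

Put $\phi'=\omega(\iota(h))\phi$. By the Siegel--Weil formula the coefficient $\cE^\flat_{m,T}(\iota(h))$ is a constant times the integral over $\SO(V)(F)\backslash\SO(V)(\bA)$ of the sum of $\phi'$ over the pairs in $V^2$ with Gram matrix $T$. Such a pair is $(\xi y,y)$ with
\[
\Nm y=T_2,\qquad \Nm\xi=T_1/T_2,\qquad T_2\tr\xi=B,
\]
so that $\chi_T=\chi_\xi$. The vectors of norm $T_2$ form one orbit, whose stabilizer is $\bG$ acting on $\xi$ by conjugation. Unfolding, the coefficient becomes a constant times
\begin{equation}\label{unfold}
\int_{\bG(F)\backslash\bG(\bA)}\sum_\xi f'(b^{-1}\xi b)\,db,\qquad f'(\xi)=\int_{\Nm y=T_2}\phi'(\xi y,y)\,dy ,
\end{equation}
where $\xi\in D$ has the above norm and trace.

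Each $f'_v$ is even, so it descends to the open subset of $\bG(F_v)$ on which the norm is $T_1/T_2$ modulo squares. Let $S'$ be a large finite set of places. For $v\in S'$ we extend $f_v'$ by zero to $\bG(F_v)$, and for $v\notin S'$ we use the characteristic function of $\PGL_2(\cO_v)$. If $S'$ is large enough, an element of $F^*$ which is a square at $S'$ and has even order elsewhere is a square. Thus summing \eqref{unfold} over $B$ gives twice the corresponding sum over all of $\bG(F)$.

At infinity $\phi'$ is built from harmonic polynomials of degrees $k_\tau-2$. So $f'_\infty$ is a matrix coefficient of $W$, and its average under conjugation is a constant times $\tr W$.

At $p$, the image of $f'_p$ under $\xi\mapsto T_2\tr\xi$ has density a constant times $\widehat\Psi_m(T)=|B|^{-1}1_{K'}(p^{2m}B)$. By Weyl's integration formula we obtain the orbital integral by dividing by $|B^2-4T_1T_2|^{1/2}=|B|$. It is therefore a constant times $p^{-4md}\,1_{K'}(p^{2m}B)$. For large $m$ the ratio of the eigenvalues of $\xi$ is multiplicatively close to $T_1T_2/B^2$. So $p^{2m}B\in K'$ holds if and only if $\xi$ is conjugate into $t(z_mJ)$. This proves \eqref{link}, with $f$ a constant multiple of the product of the functions at the finite places $v\nmid p$.

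\smallskip
{\it Step 3: isolating $\Pi$.} Choose $K^p$ small enough for the finitely many functions $f$ of Step 2. Enlarge $S'$ so that $K^p$ is maximal outside $S'$. Only finitely many $\Pi'$ occur in $M$. By \cite{Ra}, those which are not quadratic twists of $\Pi$ are distinguished from $\Pi$ by the spherical Hecke algebra of $\SL_2$ away from $S'$. Choose an element $\mathbf h$ of that algebra which acts by $1$ on $\Pi$ and by $0$ on all of them.

Apply $\mathbf h$ to the sections $f_m$ through the first factor of $\iota$. This preserves $\cM$ and does not change $\cZ$. The modified local sections are polynomial, so Props.\ \ref{fourier} and \ref{mean} remain valid with the same \eqref{lin} and the same $P$.

On the characteristic function of $M_2(\cO_v)$, a spherical Hecke operator acts in the same way through the Weil representation and through left multiplication by $\SL_2(F_v)$. Indeed, a partial Fourier transform fixes this function, commutes with left multiplication, and turns the Weil representation into right multiplication. Left and right convolution agree because the spherical Hecke algebra is commutative.

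Consequently each $f$ is replaced by its convolution with $\mathbf h$. We may thus assume that $t_{\Pi'}(f,z)=0$ unless $\Pi'$ is a quadratic twist of $\Pi$, in which case $\cL(\Pi')=\cL(\Pi)$.

\smallskip
{\it Step 4: conclusion.} Prop.\ \ref{wtf} now gives
\[
\Sigma_\cR(f,z_m)-\cL(\Pi)\,\Sigma_1(f,z_m)\to0 .
\]
The factor $a^{-2m}p^{-4md}\kappa_0(z_m)$ is bounded, since its valuation is
\[
2m\sum_\tau k_\tau-4md+4m\sum_\tau(1-k_\tau/2)+O(1)=O(1).
\]
By \eqref{link} it follows that $\sum_{i,T}w_m(i,T)\big(\cR(\chi_T)-\cL(\Pi)\big)\to0$. Together with Prop.\ \ref{mean} this yields
\[
\frac1{r!}L_p^{(r)}(\Ad\Pi,0)=\cL(\Pi)\,L^\flat(\Ad\Pi),
\]
as claimed. \qed

\end{document}
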